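\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\dd}{\operatorname{d}}

\title[Degree growth is undecidable]{Degree growth of birational self-maps of $\PP^3$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every counter machine an explicit birational self-map $f$ of $\PP^3$ defined over $\Q$. If the machine halts, then $f$ has an algebraically stable model, the degrees of its iterates satisfy a linear recurrence, and $\lambda_1(f)$, $\lambda_2(f)$ are distinct algebraic integers. Otherwise $\lambda_1(f)=\lambda_2(f)$ is transcendental. Hence no algorithm decides any of these properties. The existence of a stable model is already undecidable in a single one-parameter family.
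\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a dominant rational self-map of the complex projective space $\PP^k$, and let $\dd(f)$ be the degree of the coprime homogeneous polynomials defining it. The {\it first dynamical degree} of $f$ is
$$\lambda_1(f):=\lim_{n\to\infty}\dd(f^n)^{1/n}.$$
More generally, $\lambda_p(f)$ is the growth rate of the degrees of the preimages of a generic linear subspace of codimension $p$. A birational self-map of $\PP^3$ has $\lambda_0=\lambda_3=1$ and $\lambda_2(f)=\lambda_1(f^{-1})$. It is {\it cohomologically hyperbolic}, meaning that one dynamical degree exceeds all the others, exactly when $\lambda_1\ne\lambda_2$.

The standard way to compute $\lambda_1(f)$, and to construct a Green current as in \cite{si}, is to look for a model of the following kind.

\begin{defi}
A {\rm stable model} of $f$ is a normal $\Q$-factorial projective variety $X$, birational to $\PP^k$, on which the induced map satisfies $(f^n)^*=(f^*)^n$ on $N^1(X)_\Q$ for all $n\geq1$.
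\end{defi}

If a stable model exists, then $\lambda_1(f)$ is the spectral radius of a rational matrix, so it is algebraic. Nguy\^en \cite{ng} names the degree growth of maps which are not algebraically stable as the first of two fundamental problems. He treats it in \cite{nv,ng} for quasi-algebraically stable maps, whose degrees obey a three-term recurrence. A general solution should answer the following questions.

\smallskip
\noindent{\bf Problem 1.} Which maps have a stable model?

\noindent{\bf Problem 2.} When does $\dd(f^n)$ satisfy a linear recurrence, and when is $\lambda_1(f)$ algebraic?

\noindent{\bf Problem 3.} Which maps are cohomologically hyperbolic?
\smallskip

Diller and Favre \cite{df} proved that every birational self-map of $\PP^2$ becomes stable after finitely many blow-ups, so its degrees satisfy a linear recurrence. Favre and Jonsson \cite{fj} obtained a recurrence for polynomial maps of $\C^2$. On the other hand, monomial maps may have no stable model \cite{fa} and no recurrence \cite{hp}. Bell, Diller and Jonsson \cite{bdj} found a map of $\PP^2$ with transcendental $\lambda_1$, and together with Krieger \cite{bdjk} they found birational examples on $\PP^3$.

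The results that hold for general maps are asymptotic or numerical. When $\lambda_1^2>\lambda_2$ one has $\dd(f^n)\sim C\lambda_1^n$, by Boucksom--Favre--Jonsson \cite{bfj} and Dang--Favre \cite{daf}. Hu \cite{hu} showed that $\dd(f^n)/\lambda_1^n$ always grows at most polynomially. Xie \cite{xi} gave an algorithm that computes the dynamical degrees to any prescribed precision.

We show that Problems 1--3 admit no algorithmic solution, even for birational self-maps of $\PP^3$ over $\Q$. The reason is that the orbit of one contracted plane can carry out an arbitrary computation. The maps used are compositions of two shears. We write $z=(x,y)$, and $z^m=x^{m_1}y^{m_2}$ for $m\in\Z^2$.

\begin{defi}\label{def_map}
A {\rm billiard} consists of the following data:
\begin{itemize}
\item a function $v=(v^1,v^2):\Q\to(2\Z)^2$, the {\rm velocity}, with finite support $S$ and with $\sum_r v(r)=0$;
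\item a set $\M=\{(1,0),(0,1),(K,K'),(K',K)\}$, where $K>K'>1$ are coprime, and nonzero integers $\gamma_m$ for $m\in\M$;
\item a number $\kappa\in\{2,1/2\}$.
\end{itemize}
The associated birational map is $f:=B\circ A$, where
\begin{align*}
A(x,y,s)&:=\Big(\kappa x\prod_{r\in S}(s-r)^{v^1(r)},\ \kappa y\prod_{r\in S}(s-r)^{v^2(r)},\ s\Big),\\
B(x,y,s)&:=\Big(x,\ y,\ s+\sum_{m\in\M}\gamma_m\frac{z^m}{1+z^m}\Big).
\end{align*}
\end{defi}

Along the orbit of a plane $\{s=r\}$, the orders of vanishing of $x$ and $y$ serve as two counters, and the value of $s$ serves as the state of the machine. Keeping the state in a value, rather than in an order of vanishing, is what makes three variables enough.

Several ingredients come from earlier work. Degrees are computed from the orbits of contracted hypersurfaces in \cite{bf,nv}, and the count used here is close to Halburd's \cite{ha}. The use of a power series equation for $\lambda_1$ together with Evertse's theorem is taken from \cite{bdj}. The arithmetic coding of machines is due to Minsky \cite{mi} and Conway \cite{co}, and reversible simulation to Bennett \cite{be} and Morita \cite{mo}. For undecidability in piecewise affine dynamics, see Moore \cite{moo}.

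The results are stated in Section 2, and the Main Theorem is proved in Section 3. Section 4 constructs the one-parameter family.

\section{Statement of the main result}

\subsection{Counter machines}
A {\it counter machine} has finitely many states, finitely many counters holding non-negative integers, and finitely many instructions. An instruction consists of a source state, a condition, an increment in $\{-1,0,1\}$ for each counter, and a target state. The condition is a conjunction of tests ``$=0$'' or ``$>0$'' on some of the counters, and only counters tested to be positive may be decremented. Instructions with the same source have incompatible conditions.

The machine starts in a given initial state with all counters zero. It {\it halts} if it reaches a configuration to which no instruction applies. By Minsky \cite{mi}, no algorithm decides whether a given counter machine halts. Moreover, if the first counter is started at an arbitrary value, there is a single machine for which the set of values leading to a halt is not recursive.

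\subsection{Statement of the main result}

\begin{mainthm}
There is an algorithm which associates with every counter machine a birational self-map $f$ of $\PP^3$, defined over $\Q$, with the following properties.
\begin{itemize}
\item[(i)] If the machine halts, then $f$ has a stable model with at worst quotient singularities, the sequence $\dd(f^n)$ satisfies a linear recurrence, and $\lambda_1(f)$, $\lambda_2(f)$ are distinct algebraic integers.
\item[(ii)] If the machine does not halt, then $\lambda_1(f)=\lambda_2(f)$ is transcendental. In particular $f$ has no stable model, and $\dd(f^n)$ satisfies no linear recurrence.
\end{itemize}
\end{mainthm}

\begin{cor}\label{cor_main}
Let $k\ge3$. For birational self-maps $f$ of $\PP^k$ over $\Q$, each of the following properties is undecidable:
\begin{itemize}
\item[(a)] $f$ has a stable model;
\item[(b)] $\dd(f^n)$ satisfies a linear recurrence;
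\item[(c)] $\lambda_1(f)$ is algebraic.
\end{itemize}
It is also undecidable whether two such maps have the same first dynamical degree and, for $k=3$, whether $f$ is cohomologically hyperbolic.
\end{cor}

Indeed, for $k>3$ one takes the product with an identity map, which changes none of the degrees $\dd(f^n)$. For the comparison of two maps one uses $f$ and $f^{-1}$. The bound $k\ge3$ is optimal for (a)--(c), since these always hold when $k=2$ \cite{df}.

Undecidability does not require maps of unbounded degree.

\begin{theorem}\label{thm_family}
There is a family $(f_e)_{e\in\N}$ of birational self-maps of $\PP^3$, given by one formula whose coefficients are polynomials in $e$ over $\Q$, such that for each of the properties {\rm (a)--(c)} the set of $e$ for which $f_e$ has this property is not recursive.
\end{theorem}

Two further consequences follow from the Main Theorem. First, when a recurrence for $\dd(f^n)$ exists, its order has no computable bound in terms of $f$. Otherwise a nonzero Hankel determinant would certify that a machine does not halt. Second, take a machine that searches for a contradiction in ZFC. If ZFC is consistent, the resulting map has a transcendental dynamical degree, and ZFC cannot prove this.

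The stable models we construct are singular in general. We do not prove that the existence of a {\it smooth} stable model is undecidable, nor that algebraic stability on $\PP^3$ itself is.

\section{Proof}

Fix a billiard. For $u=(a,b)\in\R^2$ put
$$\chi(u):=\sum_{m\in\M,\ m\cdot u<0}\gamma_m,\qquad \|u\|:=\frac12\sum_{m\in\M}|m\cdot u|.$$
One {\it step} of the billiard is the map
\begin{equation}\label{eq_step}
(s,u)\longmapsto\big(s+\chi(u'),\,u'\big),\qquad u':=u+v(s).
\end{equation}
Let $(s_r(j),u_r(j))_{j\ge0}$ be the trajectory of $(r,0)$. We call the billiard {\it admissible}, with {\it start} $r_*\in S$, if the following conditions hold.
\begin{itemize}
\item[(A1)] $m\cdot u_r(j)\neq0$ for all $r\in S$, $j\ge1$ and $m\in\M$.
\item[(A2)] For $r\in S\setminus\{r_*\}$, we have $s_r(j)\notin S$ for all $j\ge1$, and $s_r(j)\to+\infty$.
\item[(A3)] $s_{r_*}(j)\ne r_*$ for all $j\ge1$.
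\end{itemize}
The trajectory of $(r_*,0)$ is called the {\it run} and is denoted by $(s(j),u(j))$. The run {\it escapes} if $s(j)\to+\infty$. Define the non-negative integers
$$D:=\sum_{r\in S}\|v(r)\|,\qquad c_j:=\|u(j)\|+\|v(s(j))\|-\|u(j+1)\|\quad(j\ge1).$$

We identify a prime divisor on a birational model of $\PP^3$ with its normalized valuation $\nu$. Its image $f(\nu)$ is the valuation $\varphi\mapsto\nu(\varphi\circ f)$. This is again a prime divisor, because $f$ is birational. We need three kinds of prime divisors.
\begin{itemize}
\item The {\it ordinary} divisors are the irreducible surfaces of $(\C^*)^2\times\C$.
\item For $r\in\Q$ and $u=(a,b)\in\Z^2$, let $E(r,u)$ be the divisor $\{s=r\}$ in the coordinates $x/(s-r)^a$, $y/(s-r)^b$, $s$. Thus $E(r,0)$ is an ordinary plane.
\item A divisor is {\it polar} if $\nu(s)=-1$, $\nu(x)=\nu(y)=0$, and its center on the torus $(\C^*)^2$ is a curve $\{z^m=-\kappa^l\}$ with $m\in\M$, $l\ge0$.
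\end{itemize}

\begin{lem}\label{lem_orbits}
1) The four ordinary divisors $A^{-1}\{z^m=-1\}$ have polar images, and so do all polar divisors. Every other ordinary divisor, except the planes $E(r,0)$ with $r\in S$, has an ordinary image.

2) Let $u\in(2\Z)^2$, and suppose that $u':=u+v(r)$ is orthogonal to no $m\in\M$. Then $f(E(r,u))=E(r+\chi(u'),u')$.

3) The planes $\{x=0\}$ and $\{y=0\}$ are fixed. All iterated images of the plane at infinity satisfy $\nu(x)=\nu(y)=\nu(s)=-1$.

Among the divisors considered in 1)--3), the function $(1+z^m)\circ A$ vanishes only on $A^{-1}\{z^m=-1\}$, and it does so to order one.
\end{lem}

\begin{proof}
On $(\C^*)^2\times\C$, the map $A$ is an automorphism off the planes $\{s=r\}$, $r\in S$. The map $B$ is an automorphism off the four distinct irreducible surfaces $\{z^m=-1\}$, and $s\circ B$ has a simple pole on each of them.

Since $\sum v(r)=0$, the map $A$ acts at $s=\infty$ by $z\mapsto\kappa z$. It therefore moves the center of a polar divisor to a curve $\{z^m=-\kappa^l\}$ with $l>0$. At the generic point of this curve the sum defining $B$ is regular. This proves 1).

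The same sum is regular at the generic points of $\{x=0\}$ and $\{y=0\}$, and along any $\nu$ with $\nu(x)=\nu(y)=-1$. This gives 3).

For 2), the definition of $A$ gives $A(E(r,u))=E(r,u')$. Along $E(r,u')$ the function $z^m/(1+z^m)$ equals $0$ if $m\cdot u'>0$ and $1$ if $m\cdot u'<0$, up to a term of order $|m\cdot u'|\ge2$. Hence
$$s\circ B-r-\chi(u')=(s-r)+\mathcal O((s-r)^2),$$
and $B(E(r,u'))=E(r+\chi(u'),u')$. The last assertion was checked along the way.
\end{proof}

In the next lemma, $\Phi$ takes the place of the characteristic polynomial of \cite{nv,ng}.

\begin{lem}\label{lem_degree}
Suppose that the billiard is admissible, that $c_j\le c$ for all $j\geq 1$, and that $D\ge2c+5$. Then
$$\Phi(t):=(1-t)^2-Dt+\sum_{j\ge1}c_jt^{j+1}$$
has exactly one zero $\zeta$ in $\{|t|\le1/2\}$. We have $0<\zeta<1/(c+2)$ and $\lambda_1(f)=1/\zeta$. If the run escapes, then $\dd(f^n)$ satisfies a linear recurrence.
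\end{lem}

\begin{proof}
Write $f^n=(x_n,y_n,s_n)$ and $z_n=(x_n,y_n)$. The degree of a rational function on $\PP^3$ is the degree of its zero divisor, or equivalently of its polar divisor. Put
$$\sigma_n:=\deg s_n,\qquad \pi_n:=\sum_{m\in\M}\deg z_n^m.$$
For an irreducible surface $H\subset\PP^3$, the order of $\varphi\circ f^n$ along $H$ is the value of the valuation $f^n(H)$ on $\varphi$. By (A1), Lemma \ref{lem_orbits} describes all the divisors $f^n(H)$. Let $u_H(n)\in\Z^2$ be the vector of orders of $x_n,y_n$ along $H$. Counting both zeros and poles gives
\begin{equation}\label{eq_pi}
\pi_n=\sum_H\deg H\cdot\|u_H(n)\|.
\end{equation}

Let $N_r(n)$ be the total degree of the surfaces $H$ with $f^n(H)=E(r,0)$. By (A2), the zero divisor of $s_n-r$, for $r\in S$, consists of these surfaces and of those which follow the run and are at a state $s(j)=r$ with $j\geq1$. All multiplicities are one. By (A3) we get $N_{r_*}(n)=\sigma_n$, and then
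\begin{equation}\label{eq_N}
N_r(n)=\sigma_n-\sum_{1\le j\le n,\ s(j)=r}\sigma_{n-j}.
\end{equation}
The vector $u_H(n)$ changes only at a plane $E(r,0)$ with $r\in S$, or along the run. So (\ref{eq_pi}) and (\ref{eq_N}) yield
\begin{align*}
\pi_{n+1}-\pi_n&=\sum_{r\in S}N_r(n)\|v(r)\|+\sum_{j=1}^n\sigma_{n-j}\big(\|u(j+1)\|-\|u(j)\|\big)\\
&=D\sigma_n-\sum_{j=1}^nc_j\sigma_{n-j}.
\end{align*}

By Lemma \ref{lem_orbits}, the poles of $s_{n+1}$ are simple. They are the poles of $s_n$ and the zeros of the four functions $1+z_{n+1}^m$, and no two of these five divisors have a common component. Hence
\begin{equation}\label{eq_sigma}
\sigma_{n+1}=\sigma_n+\pi_{n+1}.
\end{equation}
Since $\sigma_0=1$, the two recurrences give
\begin{equation}\label{eq_series}
\sum_{n\ge0}\sigma_nt^n=\frac{1+(\pi_0-1)t}{\Phi(t)}.
\end{equation}

On $\{|t|=1/2\}$ we have $|\Phi(t)+Dt|\le9/4+c/2<D/2$. By Rouch\'e's theorem, $\Phi$ has exactly one zero $\zeta$ in the disc. Moreover $\Phi(0)=1$ and $\Phi(2/D)<-1+8c/D^2<0$, so $0<\zeta<2/D<1/(c+2)$. The numerator in (\ref{eq_series}) is positive at $\zeta$, so the series has radius of convergence $\zeta$. Finally,
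\begin{equation}\label{eq_deg}
\dd(f^n)=\sigma_n+\sum_{r\in S}\sum_{j=1}^nN_r(n-j)\,\mu(u_r(j)),
\end{equation}
where $\mu(a,b):=\max(0,-a,-b)$. Thus $\sigma_n\le\dd(f^n)\le\sigma_n+\pi_n\le2\sigma_n$ for $n\ge1$, and $\lambda_1(f)=1/\zeta$.

If the run escapes, then every sequence $u_r(j)$ is eventually constant, $\Phi$ is a polynomial, and the sum in (\ref{eq_N}) has boundedly many terms. By (\ref{eq_deg}), the series $\sum\dd(f^n)t^n$ is then rational.
\end{proof}

\begin{lem}\label{lem_stable}
If the billiard is admissible and the run escapes, then $f$ has a stable model with at worst quotient singularities.
\end{lem}

\begin{proof}
Let $Y$ be a smooth projective toric surface whose fan contains both rays of each line $\{m\cdot u=0\}$, $m\in\M$. For each $r\in S$, the sequence $s_r(j)$ is eventually an increasing arithmetic progression. Choose $s^+>\max S$ so large that these sequences never return to $(-\infty,s^+]$ after leaving it.

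Only finitely many of the divisors $E(s_r(j),u_r(j))$, $j\geq 1$, have $s_r(j)\le s^+$. We extract exactly these divisors from $Y\times\PP^1$. Near a fiber $\{s=r\}$ this variety is toric with coordinate $s-r$, and $E(r,u)$ is extracted by the star subdivision at $(u,1)$. We obtain a projective variety $X$ which is locally simplicial toric. So $X$ is $\Q$-factorial and has quotient singularities.

We claim that, for every prime divisor $H$ of $X$ and every $n$, either $f^n(H)$ is a divisor on $X$, or $f$ is regular at the generic point of its center. The toric boundary divisors of $Y$ times $\PP^1$, and the divisor $Y\times\{\infty\}$, are fixed by $f$. By Lemma \ref{lem_orbits}, two cases remain.

\noindent{\bf Case 1:} $f^n(H)$ is polar. Regularity was seen in the proof of Lemma \ref{lem_orbits}, and the fiber $\{s=\infty\}$ has not been modified.

\noindent{\bf Case 2:} $f^n(H)=E(r,u)$ with $r>s^+$. Near the fiber $\{s=r\}$, the map $A$ acts by the torus of $Y$, so it is regular and preserves the center of $E(r,u)$. By (A1) and the choice of the fan, each $z^m$ or its inverse is regular and vanishes at the generic point of this center. So $B$ is regular there. Both the center and its image lie in unmodified fibers. This proves the claim.

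Let $W$ be a Cartier divisor on $X$. By the claim, the order of $f^*W$ along $f^n(H)$ equals the order of $W$ along $f^{n+1}(H)$. This says that $(f^n)^*(f^*W)=(f^{n+1})^*W$, so $X$ is a stable model.
\end{proof}

We will use the following theorem of Evertse \cite[Theorem 2]{ev}, see also \cite[Proposition 6.2.1]{eg}. Let $F\subset\R$ be a number field, with absolute values $|\cdot|_w$ normalized so that the product formula holds. Let $\mathcal W$ be a finite set of places containing the infinite ones, and let $n\ge1$ and $\varepsilon>0$. Then there is $C_0>0$ such that
\begin{equation}\label{eq_evertse}
\Big|\sum_{i=0}^nx_i\Big|\prod_{i=0}^n\prod_{w\in\mathcal W}|x_i|_w\ \ge\ C_0\,\max_i|x_i|\prod_{w\in\mathcal W}\max(1,|x_0|_w,\dots,|x_n|_w)^{-\varepsilon}
\end{equation}
for all $\mathcal W$-integers $x_0,\dots,x_n$ with no vanishing nonempty subsum. The next lemma is a variant of results of Corvaja and Zannier \cite{cz}.

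\begin{lem}\label{lem_trans}
Let $m_1<m_2<\cdots$ be an infinite sequence of positive integers with at most $L$ terms in each interval $[T,2T]$. Let $e_i$ be integers with $0<|e_i|\le c$, and let $\zeta$ be an algebraic number with $0<\zeta\le1/(c+2)$. Then $\xi:=\sum e_i\zeta^{m_i}$ is transcendental.
\end{lem}

\begin{proof}
Since $c\zeta/(1-\zeta)<1$, the first term of any nonempty subseries dominates the rest. So no such subseries vanishes.

Suppose that $\xi$ is algebraic. Let $F:=\Q(\zeta,\xi)$, and choose $\mathcal W$ so that $\zeta$ is a $\mathcal W$-unit and $\xi$ is a $\mathcal W$-integer. For $h\ge1$ put
$$x_0:=\sum_{i\le h}e_i\zeta^{m_i}-\xi,\qquad x_i:=e_{h+i}\zeta^{m_{h+i}}\quad(1\le i\le n).$$
Up to sign, each nonempty subsum is a nonempty subseries, so (\ref{eq_evertse}) applies.

There is $C>1$, independent of $h$ and $n$, with the following properties. The left side of (\ref{eq_evertse}) is $\mathcal O(\zeta^{m_{h+n}}C^{m_h})$ as $h\to\infty$, and the right side is at least $C_0\zeta^{m_{h+1}}C^{-\varepsilon m_{h+n}}$. Choose $\varepsilon$ with $C^\varepsilon\le\zeta^{-1/2}$. Then
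$$\tfrac12\,m_{h+n}\log(1/\zeta)\le m_{h+1}\log(C/\zeta)+\mathcal O(1).$$
But $m_{h+n}\ge2^{\lfloor(n-1)/L\rfloor}m_{h+1}$. Fixing $n$ large and letting $h\to\infty$ gives a contradiction.
\end{proof}

It remains to make the run simulate a machine. The step (\ref{eq_step}) is invertible, so we first need an injective model of computation.

\begin{lem}\label{lem_collatz}
From a counter machine one can compute an integer $P$, a set of {\rm active} residue classes modulo $P$, and a map $g$ defined on the large integers of the active classes, with the following properties.
\begin{itemize}
\item[1)] $g(N)\ge2N$. On each active class, $g$ is the restriction of an affine bijection onto a residue class of some modulus. These image classes are pairwise disjoint.
\item[2)] There is a residue class disjoint from all the image classes in which one can compute arbitrarily large $N_0$ such that the machine halts if and only if the $g$-orbit of $N_0$ reaches an inactive class.
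\end{itemize}
\end{lem}

\begin{proof}
After adding idle states, we may assume that no instruction enters the initial state and that at most two enter any other state. We make the machine {\it reversible}, in the sense that a configuration determines the instruction which produced it.

Add two counters $h,w$. Suppose that two instructions, numbered $i=0,1$, enter a state $q$. Add the test $w=0$ to them, and redirect them to new states $q_i$. Introduce two more states $q'_0,q'_1$ and the following instructions.
\begin{itemize}
\item In $q_i$: if $h>0$, decrement $h$, increment $w$ and stay; if $h=0$, go to $q'_i$.
\item In $q'_1$: increment $h$ and go to $q'_0$.
\item In $q'_0$: if $w>0$, decrement $w$, increment $h$ and go to $q'_1$; if $w=0$, go to $q$.
\end{itemize}
This detour replaces $(h,w)=(h,0)$ by $(2h+i,0)$ and changes no other counter. The two ways of entering $q_i$ are distinguished by whether $w=0$. The two ways of entering $q'_i$ are distinguished by whether $h=0$. So the new machine is reversible, and it halts exactly when the old one does.

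Number its states $0,\dots,Q-1$, the initial state being $0$. Attach distinct primes $p_i$ to the counters, and choose a prime $\ell\ge4\prod p_i$. An integer $N=Qn+q$ with $n\geq1$ and $0\le q<Q$ encodes the configuration with state $q$ whose $i$-th counter is the exponent of $p_i$ in $n$. The applicable instruction, if there is one, depends only on $N$ modulo $P:=Q\prod p_i$. If it has increments $e_i$ and target $q'$, put
$$g(N):=Q\,\ell n\prod p_i^{e_i}+q'.$$
Reversibility makes $g$ injective, which gives 1). For 2), take the class $0$ modulo $Q$ and $N_0=Q\ell^l$ with $l$ large.
\end{proof}

The next lemma is the main construction.

\begin{lem}\label{lem_machine}
From a counter machine one can compute $\M$, integers $\gamma_{(1,0)}$ and $\gamma_{(0,1)}$, two finitely supported functions $v_1,v_2:\Z\to(2\Z)^2$ with the same sum, and $r_*\in\Z$, such that the following holds for $v=v_1$ and for $v=v_2$.
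\begin{itemize}
\item[1)] No nonzero value of $v$ is orthogonal to an $m\in\M$. Each nonzero vector $\pm v(r)$, other than $v(r_*)$, has negative product with $(K,K')$ or $(K',K)$.
\item[2)] For $j\geq1$, the run has $s(j)\ne r_*$, the coordinates of $u(j)$ are nonzero, and $u(j)$ has positive product with $(K,K')$ and $(K',K)$. In particular, the run does not depend on the two remaining numbers $\gamma_m$.
\item[3)] There is $c$ with $c_j\le c$ for all $j\geq1$, and $D\ge2c+5$.
\item[4)] If the machine halts, both runs escape, and their sequences $(c_j)$ are different.
\item[5)] If it does not halt, the two sequences $(c_j)$ coincide. The set of $j$ with $c_j\ne c_{j-1}$ is then infinite, and has boundedly many elements in each interval $[T,2T]$.
\end{itemize}
\end{lem}

\begin{proof}
Let $P$ and $g$ be as in Lemma \ref{lem_collatz}.

\smallskip
\noindent{\bf Step 1:} a circuit computing $g$.

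A {\it circuit} has vertices $0,\dots,h$ and edges going from smaller to larger vertices. It has one more edge, the return edge, from $h$ to $0$. Each vertex carries integers $p,q\ge1$ and $\delta\in\Z$. It has either $p$ outgoing edges or none, numbered $i=0,1,\dots$ by increasing target. It has at most $q$ incoming edges, numbered $j=0,1,\dots$ by decreasing source. An integer $n$ arriving by the edge $j$ leaves by the edge $i$ for which $p$ divides $n+i+j$, and it becomes
\begin{equation}\label{eq_gate}
\frac qp\,(n+i+j)-i-j+\delta.
\end{equation}
At a vertex with no outgoing edge, the computation stops.

If the class $-i$ modulo $P$ is active, let $M_i$ be the modulus of its image class. Let $M$ be a common multiple of the $M_i$ and of the modulus in Lemma \ref{lem_collatz}, 2). We take five consecutive layers of vertices.
\begin{itemize}
\item The first is the vertex $0$, with $(p,q)=(P,1)$.
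\item The second consists of the targets of its $P$ edges. The $i$-th one has $(p,q)=(M/M_i,1)$ if $-i$ is active. Otherwise it is a {\it halting vertex}, with $(p,q)=(1,1)$ and no outgoing edge.
\item The third has one vertex with $(p,q)=(1,1)$ at the end of each edge leaving the second layer.
\item The fourth has $M$ vertices with $(p,q)=(1,1)$, each joined to $h$.
\item The fifth is the vertex $h$, with $(p,q)=(1,M)$.
\end{itemize}
Outside the fourth layer we put $\delta=0$.

The inputs $N$ at the vertex $0$ which reach a given vertex of the third layer form one class modulo $PM/M_i$. The map $g$ sends this class onto a class $-j$ modulo $M$, where $0\le j<M$. Join the vertex to the source of the $j$-th incoming edge of $h$. Different vertices give different $j$, because the image classes are disjoint.

By (\ref{eq_gate}), the output of $h$ along this path is an affine function of $N$. It has the same slope as $g$ and takes values in the same class modulo $M$. We choose $\delta$ at the vertex of the fourth layer so that this function equals $g$. One round of the circuit now sends $N$ to $g(N)$, or stops if $N$ is inactive.

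The class of $N_0$ modulo $M$ corresponds to a vertex $w_*$ of the fourth layer with no incoming edge. At such vertices we put $\delta=0$. A suitable integer $n_0$ inserted at $w_*$ arrives at the vertex $0$ as $N_0$, and $n_0\to\infty$ with $N_0$.

\smallskip
\noindent{\bf Step 2:} the velocities.

We work with vectors in $(\frac12\Z)^2$ and multiply them all by $4$ at the end. Put $L:=3h+3$, $\gamma_{(1,0)}:=L+1$ and $\gamma_{(0,1)}:=-L$. The {\it cell} $[X,Y]$ is the integer $(L+1)X-LY$. The cells of the box $0\le X\le L$, $0\le Y\le L+1$ are distinct, except that $[L,L+1]=[0,0]$.

As long as the products with $(K,K')$ and $(K',K)$ are positive, the step (\ref{eq_step}) reads as follows. Add the velocity of the current cell to $(a,b)$. Then stay in the cell if $a,b>0$, move one cell to the right if $a<0$, and move one cell up if $b<0$.

For a vertex $w$ with data $p,q,\delta$, write $\delta^\pm:=\max(\pm\delta,0)$ and put
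\begin{gather*}
v_1[3w,3w]:=(-p,q),\\
v_1[3w+1,3w]:=(-1,1+\delta^+),\qquad v_1[3w+2,3w]:=(1,-1-\delta^-).
\end{gather*}
We call the first cell the {\it gate} of $w$, and the other two its {\it correctors}. For an edge from $w$ to $w'>w$, give the cell $[3w',3w]$ the velocity $(1,-1)$. For the return edge, do the same with $[L,3h]$. Finally, put
$$r_*:=[3w_*,3w_*-1],\qquad v_1(r_*):=(n_0-\tfrac12,-\tfrac12).$$
All other cells have velocity zero for now. Let $v_2$ be obtained from $v_1$ by deleting the correctors of the halting vertices. Then $v_1$ and $v_2$ have the same sum.

\smallskip
\noindent{\bf Step 3:} the run follows the circuit.

After the first step, $a$ and $b$ lie in $\frac12+\Z$, so they never vanish. Call $n:=a+b+1$ the {\it value}. Suppose that the run arrives at a gate with a large value $n$ and with $b=-j-\frac12$, where $0\le j<q$. This is the situation after the first step, at the gate of $w_*$, with $j=0$ and $n=n_0$.

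The next step makes $b$ positive. The run then stays at the gate until, after $\tau$ steps, $a$ becomes $-i-\frac12$ with $0\le i<p$. Hence $n=p\tau-i-j$, and the value is now $q\tau-i-j$.

The run now moves to the right. The two correctors keep $a$ negative, restore it to $-i-\frac12$, and add $\delta$ to the value. This gives (\ref{eq_gate}). Each edge cell in the row adds $1$ to $a$, so the run stops at the cell of the outgoing edge number $i$. It stays there until $b=-\frac12$, and then moves up to the gate of the target vertex. If the edge is the incoming edge number $j'$ of that vertex, the run crosses $j'$ edge cells on the way up. So it arrives with $b=-j'-\frac12$. Edge cells do not change the value. We are thus back in the initial situation, and the run follows the circuit.

At a halting vertex, the run moves to the right forever. The cells $[X,Y]$ with $X>L$ and $0\le Y\le L$ do not belong to the box, so the run escapes. The run never returns to $r_*$, since $w_*$ has no incoming edge.

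\smallskip
\noindent{\bf Step 4:} the remaining choices.

Every nonzero velocity other than $v(r_*)$ has nonzero integer coordinates of opposite signs. Choose primes $K',K$ so that $K'$ and $K/K'$ exceed the absolute values of all these coordinates. This choice does not depend on $N_0$.

During a round with input $N$, the value is at least $N/C-C$ and $\min(a,b)\ge-C$, where $C$ depends only on the circuit. Since $g(N)\geq 2N$, a large and computable choice of $N_0$ justifies Step 3 and gives 1) and 2).

We have $c_j\le2\|v(s(j))\|$, which gives a computable bound $c$. To obtain 3), give the velocity $(1,-1)$, in both $v_1$ and $v_2$, to sufficiently many integers smaller than all cells of the box. The run never visits them.

The two runs agree until they reach a corrector of a halting vertex. There $c_j=0$ for $v_2$. For $v_1$ we have $c_j>0$, because $(K,K')$ has positive product with $u(j)$ and negative product with $(-1,1)$. This proves 4).

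Suppose that the machine does not halt, and let $N_l:=g^l(N_0)$. The duration of the $l$-th round is comparable to $N_l$, and $N_0+\dots+N_{l-1}\le N_l$. So each interval $[T,2T]$ meets boundedly many rounds. In one round the cell changes boundedly many times. While the run stays in a cell with $u(j)$ and $u(j+1)$ in the open positive quadrant, $c_j$ is constant, because $\|\cdot\|$ is linear on that quadrant. Hence $c_j$ changes boundedly many times per round. It changes at least once per round, since it is positive during a stay at a gate and zero in a cell of velocity zero. This proves 5).
\end{proof}

\noindent{\bf Proof of Main Theorem.}
Take the data of Lemma \ref{lem_machine} and $\kappa:=2$. Define $v$ on $\frac12\Z$ by
$$v(r):=v_1(r),\qquad v(\tfrac12-r):=-v_2(r)\qquad(r\in\Z).$$
Then $\sum v(r)=0$. Let $\gamma_{(K,K')}=\gamma_{(K',K)}$ be an integer larger than $|\gamma_{(1,0)}|+|\gamma_{(0,1)}|+\operatorname{diam}S$. Let $f$ be the map of this billiard.

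By Lemma \ref{lem_machine}, 1), the trajectory of $(r,0)$ with $r\in S\setminus\{r_*\}$ jumps beyond $\max S$ at its first step. From then on $u=v(r)$ is constant and $s$ increases by the same amount at each step. Together with Lemma \ref{lem_machine}, 2), this shows that the billiard is admissible. Its run is that of $v_1$.

The inverse $f^{-1}$ is conjugate to $B^{-1}\circ A^{-1}$. Conjugating further by $s\mapsto\frac12-s$ turns $B^{-1}$ into $B$. It turns $A^{-1}$ into the map $A$ with constant $1/2$ and velocity $v^\dagger(r):=-v(\frac12-r)$; no sign appears, because the exponents are even. This is the same construction with $v_1$ and $v_2$ exchanged. So $f^{-1}$ is birationally conjugate to the map of an admissible billiard which has the same $D$ and whose run is that of $v_2$.

Let $c_j^\dagger$, $\Phi^\dagger$, $\zeta^\dagger$ refer to this second billiard. By Lemma \ref{lem_degree} and the birational invariance of $\lambda_1$,
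$$\lambda_1(f)=1/\zeta,\qquad\lambda_2(f)=1/\zeta^\dagger,\qquad \Phi(t)-\Phi^\dagger(t)=\sum_{j\geq1}(c_j-c_j^\dagger)t^{j+1}.$$

\smallskip
\noindent{\bf Part (i).} Suppose that the machine halts. Lemma \ref{lem_stable} gives the stable model, and Lemma \ref{lem_degree} gives the recurrence. Both $\Phi$ and $\Phi^\dagger$ are integer polynomials with constant term $1$, so $\lambda_1(f)$ and $\lambda_2(f)$ are algebraic integers. The difference $\Phi-\Phi^\dagger$ is nonzero, and its coefficients are integers of absolute value at most $c$. At $\zeta<1/(c+2)$ its first nonzero term dominates the rest. Hence $\Phi^\dagger(\zeta)\neq0$ and $\zeta\ne\zeta^\dagger$.

\smallskip
\noindent{\bf Part (ii).} Suppose that the machine does not halt. Then $\Phi=\Phi^\dagger$, so $\lambda_1(f)=\lambda_2(f)$. The equation $(1-\zeta)\Phi(\zeta)=0$ shows that
$$\sum_{j\ge2}(c_j-c_{j-1})\zeta^{j}\in\Q(\zeta).$$
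If $\zeta$ were algebraic, this sum would be transcendental by Lemma \ref{lem_machine}, 5) and Lemma \ref{lem_trans}. Therefore $\lambda_1(f)$ is transcendental. A stable model, or a linear recurrence for the integers $\dd(f^n)$, would make it algebraic. \qed

\section{A one-parameter family}

We prove Theorem \ref{thm_family}. In Section 3 the input $n_0$ is an exponent in the formula for $f$. We now turn it into a coefficient, by making the value grow while the run moves along a row.

\subsection{Construction}
Keep $A$, with $\kappa=2$, and replace $B$ by
$$\widetilde B(x,y,s):=\Big(x,\ \frac y{(1+x)^2},\ s+\sum_{m\in\M}\gamma_m\frac{z^m}{1+z^m}\Big).$$
The step becomes
$$(s,u)\longmapsto(s+\chi(u'),Tu'),\qquad T(a,b):=\big(a,\ b+2\max(-a,0)\big),$$
where $u'=u+v(s)$ as before. Condition (A1) is now imposed on the vectors $u'$.

Take a machine whose halting set, as a function of the initial value $i$ of the first counter, is not recursive. In Lemma \ref{lem_collatz} this input is encoded by $N_0=Qp_1^i$. The set of halting $N_0$ remains non-recursive in at least one residue class modulo $M$. Fix such a class, and hence the vertex $w_*$.

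In Step 3 of the proof of Lemma \ref{lem_machine}, the map $T$ acts only while the run moves to the right. It adds to the value an integer which depends only on the edge taken. These integers can be absorbed in the construction of Step 1. Those of the first two layers only permute the residue classes which reach the third layer, and all of them are then compensated by the numbers $\delta$ of the fourth layer. The integer added on the return edge is cancelled by the number $\delta$ of the vertex $h$. So we again have a circuit computing $g$. Choose $K',K$ as in Step 4.

Give the cell $[3w_*,3w_*-1]$ the velocity $(1,-1)$. For $e\in\N$, put
$$r_*:=[-e-1,\,3w_*-1],\qquad v(r_*):=(-\tfrac12,\ b_0+\tfrac12),$$
with $b_0$ a fixed large integer. The run moves to the right along an empty row and gains $1$ in value at each step. It reaches the gate of $w_*$ with value $e$ plus a constant. As $e$ varies, we thus obtain all large inputs in the chosen class modulo $M$. The run never returns to $r_*$.

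To get $\sum v(r)=0$, add for each cell a half-integer carrying the opposite velocity. Add also $R$ pairs of half-integers with velocities $\pm(1,-1)$, where $R$ will be large. All these half-integers are independent of $e$, and the run does not visit them. Multiply the velocities by $4$. Choose $\gamma_{(K,K')}=\gamma_{(K',K)}$ so large that each $(r,0)$ with $r\in S\setminus\{r_*\}$ jumps beyond $\max S$. Put $f_e:=\widetilde B\circ A$. In this formula only $r_*$ depends on $e$, and it does so affinely.

The billiard is admissible. Indeed, if $r\neq r_*$ and $v(r)=4(a,b)$ with $a>0$, then $u$ stays constant. If $a<0$, then $u'$ takes the values $4(a,b+2j|a|)$ with $b>0$. These are not orthogonal to $(K,K')$, since the prime $K'$ does not divide $Ka$, and they are clearly not orthogonal to the other $m$. In both cases $s$ increases at every step.

\subsection{Orbits and stable models}
Lemma \ref{lem_orbits} holds with the new step in 2), and with three other changes.
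\begin{itemize}
\item Along the images of the plane at infinity, $\nu(s)=-1$ and $(\nu(x),\nu(y))=(-1,2j-1)$. This vector is orthogonal to no $m\in\M$.
\item Along the images of $A^{-1}\{x=-1\}$ we have $\nu(s)=-1$ and $\nu(y)=-2$, and $x$ is a constant $-2^l$.
\item The images of the other three surfaces $A^{-1}\{z^m=-1\}$ have $\nu(s)=-1$. They are centered on curves of the torus on which $x$ is nonconstant and $y$ has a pole at a point where $x\in\C^*$. Such a curve is never of the form $\{z^{m'}=\text{const}\}$ with $m'\in\M$.
\end{itemize}
So the last assertion of Lemma \ref{lem_orbits} remains true.

Suppose that the run escapes. We adapt the proof of Lemma \ref{lem_stable}. The fan of $Y$ has a cone $\theta$ spanned by $(0,1)$ and some $(-1,l)$. The map $T$ sends $\theta$ into itself, and the $T$-orbit of every vector with $a<0$ eventually stays in the interior of $\theta$. In the toric coordinates $X=1/x$, $W=x^ly$ of $\theta$, the new shear reads $W\mapsto WX^2/(1+X)^2$, which is regular at the origin.

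The toric boundary divisor of a ray is now sent to that of its image under $T$. Add to the fan the finitely many iterated images of its rays with $a<0$ which do not lie in $\theta$. Choose $s^+$ so large that, beyond $s^+$, each trajectory has either $a>0$ or $u$ in the interior of $\theta$. Then $f_e$ is regular at the generic point of every center which has not been extracted, and the proof of Lemma \ref{lem_stable} gives a stable model.

\subsection{Degrees}
Now put $\pi_{n+1}:=\sum_m\deg(z^m\circ A\circ f_e^n)$. Then (\ref{eq_N}) and (\ref{eq_sigma}) still hold, and $\dd(f_e^n)$ is comparable to $\sigma_n$. Define
$$\Sigma:=\sum_{n\geq0}\sigma_nt^n,\quad O_r:=\sum_{j\ge1,\ s(j)=r}t^j,\quad G_r:=\sum_{j\ge0}\|u_r(j)+v(s_r(j))\|\,t^j.$$
Let $D'$ and $c'_j$ be defined like $D$ and $c_j$, with $|a|/2$ in place of $\|(a,b)\|$. Put $C':=\sum c'_jt^j$ and $\varpi:=\|(0,2)\|$. The count in Lemma \ref{lem_degree} gives
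$$\Xi:=\sum_{n\geq0}\deg(x_{n+1})\,t^n=\frac{1+(D'-C')\Sigma}{1-t}.$$
Each zero of $1+x_{n+1}$ creates a permanent double pole of $y$. Therefore
$$\sum_{n\geq0}\pi_{n+1}t^n=\rho+\Sigma\sum_{r\in S}(1-O_r)G_r+\frac{\varpi t\,\Xi}{1-t}.$$
Here $\rho$ is the contribution of $\{x=0\}$, $\{y=0\}$ and the plane at infinity. It is a rational function with non-negative Taylor coefficients and no pole other than $1$. Using (\ref{eq_sigma}), we obtain
\begin{gather*}
\Sigma=\frac{(1-t)^2(1+t\rho)+\varpi t^2}{\Psi},\\
\Psi:=(1-t)^3-t(1-t)^2\sum_{r\in S}(1-O_r)G_r-\varpi t^2(D'-C').
\end{gather*}

If the run escapes, every sequence $u_r(j)$ is eventually affine in $j$, so all these series are rational. Counting poles as in (\ref{eq_deg}) then shows that $\sum\dd(f_e^n)t^n$ is rational. Thus $f_e$ has the properties (a), (b) and (c).

Suppose that the run does not escape. For $r\ne r_*$, the series $(1-t)^2G_r$ is an integer polynomial, whose value at $1$ is $\varpi\max(-v^1(r),0)$. Also $O_{r_*}=0$. Hence we can write $\Psi=\Psi_0-Rt\psi$. Here $\psi$ is a fixed polynomial with $\psi(0)>0$, and $\Psi_0(0)=1$. The coefficients of $\Psi_0$ are integers, bounded by a constant $c$ independent of $e$ and $R$. By Rouch\'e's theorem, if $R$ is large then the zero $\zeta$ of $\Psi$ of least modulus satisfies $0<\zeta<1/(c+2)$ for all $e$. The numerator of $\Sigma$ is positive at $\zeta$, so $\lambda_1(f_e)=1/\zeta$.

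The coefficient of $t^j$ in $\Psi_0$ depends only on boundedly many steps of the run preceding time $j$. Consider a long stay in a cell $r$, and discard boundedly many steps at its ends. The coefficients of $(1-t)^2G_{r_*}$ then vanish. The terms containing $O_r$ and $C'$ each contribute $\varpi\max(-v^1(r),0)$. So the coefficient is a positive constant at a gate, and it is zero at an edge cell.

As in Lemma \ref{lem_machine}, it follows that $(1-t)\Psi_0$ has infinitely many nonzero coefficients, with boundedly many in each interval $[T,2T]$. Its value at $\zeta$ is $R\zeta(1-\zeta)\psi(\zeta)$. By Lemma \ref{lem_trans}, $\zeta$ is transcendental, and $f_e$ has none of the properties (a), (b), (c).

Each of these properties is therefore equivalent to the escape of the run. The set of $e$ for which the run escapes is not recursive, and Theorem \ref{thm_family} follows. \qed

\end{document}
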